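# KPZ universality in a cone around the axis: random walks in random environment, polymers and last passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar directed polymers and last passage percolation with general i.i.d. weights having enough moments. We prove convergence to the directed landscape in every *fixed* direction sufficiently close to an axis. In particular the fluctuations are of order $N^{1/3}$ and follow the GUE Tracy–Widom law. The result applies to quenched large deviation probabilities of random walks in random environment. The proof shows that the directed landscape is a locally attracting fixed point of renormalization, modulo four changes of units.

## 1. Results

Attach i.i.d. pairs $(\omega^0_v,\omega^1_v)$ to the vertices $v=(x,t)$ of $\mathbb Z^2$. The two entries of a pair may be dependent. A path steps from $v$ to $(x+i,t+1)$, $i\in\{0,1\}$, and collects the weight $\omega_v^i$. Let $F(x,s;y,t)$ be either $\log\sum_\gamma e^{\text{weight}(\gamma)}$ or $\max_\gamma \text{weight}(\gamma)$, over paths from $(x,s)$ to $(y,t)$. The case $\omega^0=\omega^1$ gives the usual polymer and last passage percolation (LPP).

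Given a direction $\theta$ and a *normalization* $(\mu,\nu,\xi,\zeta)$ with $\xi,\zeta>0$, put, for $s,t\in N^{-1}\mathbb Z$,
$$
S_N(x,s;y,t)=\frac{F(\lfloor\theta Ns+\xi N^{2/3}x\rfloor,Ns;\lfloor\theta Nt+\xi N^{2/3}y\rfloor,Nt)-\mu N(t-s)-\nu\xi N^{2/3}(y-x)}{\zeta N^{1/3}} .
$$
Other times are rounded. Let $\mathcal L$ be the directed landscape [DOV].

**Theorem 1.** There is an absolute constant $p_0$ with the following property. Suppose that $\omega^0,\omega^1$ have finite moments of order $p_0$ and that $\sigma^2=\operatorname{Var}\omega^0>0$. Then there are $\theta_0>0$ and a normalization for each $\theta\in(0,\theta_0]$ such that $S_N\to\mathcal L$ in law, uniformly on compact sets. In particular,
$$
\frac{F(0,0;\lfloor\theta N\rfloor,N)-\mu(\theta)N}{\zeta(\theta)N^{1/3}}\Longrightarrow \mathrm{TW}_{\rm GUE}.
$$
The convergence holds along every sequence $(\theta,N)$ with $\theta\le\theta_0$ and $\theta N\to\infty$. As $\theta\to0$, we have $\mu(\theta)-\mathbb E\omega^0\sim2\sigma\sqrt\theta$ and $\zeta(\theta)\sim\sigma\theta^{-1/6}$.

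A nearest-neighbor walk that reaches $(N-k,k)$ in $N$ steps uses only the steps $e_1,e_2$. Taking $\omega^0=\log\omega(\cdot,e_1)$ and $\omega^1=\log\omega(\cdot,e_2)$ therefore gives the following.

**Corollary 2.** Consider a random walk in an i.i.d. environment on $\mathbb Z^2$. Suppose that $\omega(0,e_1)$ is not constant and that $\log\omega(0,e_1)$ and $\log\omega(0,e_2)$ have $p_0$ moments, as holds under uniform ellipticity. For $\theta\le\theta_0$ and $k=\lfloor\theta N\rfloor\to\infty$,
$$
\frac{\log P_{0,\omega}(X_N=(N-k,k))-\mu(\theta)N}{\zeta(\theta)N^{1/3}}\Longrightarrow \mathrm{TW}_{\rm GUE}.
$$

**Previous results.** For general weights, such limits were known only in thin rectangles, $k=N^a$.

- For LPP they are due to Baik–Suidan [BS] and Bodineau–Martin [BM], the latter for $a<\frac37(1-\frac2p)$ under $p$ moments. McKeown–Zhang [MZ] obtained the directed landscape in that range.
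- For polymers, Auffinger–Baik–Corwin [ABC] reached $a<3/14$.
- For random walks in random environment, Groisman–Ramírez–Saglietti–Zaninovich [GRSZ] reached the range of [BM].

In a fixed direction, Tracy–Widom limits were known for solvable weights, for example [J, BC], and for disorder that vanishes with $N$ [Ra].

**What is new.** Theorem 1 covers all $0<a<1$, and also $k$ proportional to $N$. To our knowledge it is the first Tracy–Widom limit for these models with a fixed non-solvable law in a fixed direction. Corollary 2 proves the KPZ conjecture stated in [GRSZ], suitably normalized, for velocities $(1-\theta,\theta)$ with $0<\theta\le\theta_0$.

We do not treat directions far from the axes, or velocities in the interior of the $\ell^1$ ball. The constant $p_0$ is large, so the earlier results are not superseded under weak moment assumptions.

**Method.** Near the axis, the model is close to $\mathcal L$ at one large scale. We show that the closeness then improves from scale to scale. We exchange time layers of the model for layers of $\mathcal L$. This Lindeberg scheme, and the observation that coalescence reduces several passage problems to one, come from Dauvergne–Zhang [DZ2].

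An error $\varepsilon$ in each of $K$ layers could grow to $K^{2/3}\varepsilon$. We show that four moments of the error account for this growth (Section 6). They can be cancelled by changing the four parameters of the normalization (Section 7). What remains has size about $K^{-1/12}\varepsilon$.

## 2. A finite-size criterion

### Parameters

Fix $r=10^5$ and constants $1\ll\mathsf a\ll\mathsf b\ll p$, chosen in this order. For $R$ large in terms of these, put
$$
K=\lceil R^{\mathsf a}\rceil,\qquad \varepsilon=R^{-\mathsf b},\qquad D=R^2,\qquad \Lambda=R^3,\qquad \Theta=(\log R)^{10}.
$$
Constants $C,c$ do not depend on $\mathsf a,\mathsf b,p$. We write $U\lesssim V$ for $U\le R^CV$. Thus $R^CK^{-c}$ and $K^C\varepsilon^c$ are always small. *Negligible* means $O(R^{-q})$ for every $q$. *Polynomial* means bounded by a fixed power of $R$.

### Models

A *model* is a field $S_N$, or a field
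$$
\mathcal L^z(x,s;y,t)=e^{z_1}\mathcal L(x,e^{z_2}s;y,e^{z_2}t)+z_3(t-s)+z_4(y-x),\qquad z\in\mathbb R^4 .
$$
By KPZ scaling, comparing $S_N$ with $\mathcal L^z$ is the same as comparing it with $\mathcal L$ after the change
$$
(\mu,\nu,\xi,\zeta)\mapsto\big(\mu+z_3\zeta N^{-2/3},\ \nu+z_4\zeta\xi^{-1}N^{-1/3},\ \xi e^{2z_2/3},\ \zeta e^{z_1+z_2/3}\big).\tag{2.1}
$$
Write $S^{[n]}(x,s;y,t)=n^{-1/3}S(n^{2/3}x,ns;n^{2/3}y,nt)$, so that $S_N^{[n]}=S_{nN}$.

The *layers* $S(\cdot,j;\cdot,j+1)$ are independent. By planarity each layer satisfies the quadrangle inequality
$$
\operatorname{def}([x,x'],[y,y']):=S(x,y)+S(x',y')-S(x,y')-S(x',y)\ge0 .
$$
For $f,g:\mathbb R\to[-\infty,\infty)$ bounded above, let
$$
\langle f,S,g\rangle=\sup_{x,y}\,[f(x)+S(x,0;y,1)+g(y)].
$$
The support of $f$ is $\{f>-\infty\}$. Define
$$
d_j^{\,w}(S,S')=\sup\big|\mathbb P(\langle f_a,S,g_a\rangle\le0\ \forall a\le j)-\mathbb P(\langle f_a,S',g_a\rangle\le0\ \forall a\le j)\big| .
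$$
The supremum is over space-time translates of the models and over functions supported in $[-w,w]$. By monotone approximation, finitely supported functions suffice. We abbreviate $d_j^{\,w}(S)=d_j^{\,w}(S,\mathcal L)$ and $d_j=d_j^{R^5}$.

To control tails, put $e_\alpha=S(x,s;y,t)+2\alpha(y-x)-\alpha^2(t-s)$ and
$$
X_\lambda=\sup\{e_\alpha-|x|:\ x,y\in\mathbb R,\ 0\le s\le t\le1,\ |\alpha|\le\lambda\},
$$
$$
Y_\lambda=\sup\Big\{-S-\frac{(y-x)^2}{t-s}:\ |x|\le1,\ |y-x|\le\lambda,\ s,t\in[0,2],\ t-s\ge1\Big\}.
$$
Let $\mathfrak t_\lambda(S)$ be the supremum over translates of $\|X_\lambda\vee Y_\lambda\vee0\|_p$. For $w\ge1$,
$$
\mathbb E\,\sup(e_\alpha-|x|/w)_+^p\le C_p\,w\,\mathfrak t_\lambda^p .\tag{2.2}
$$
To see this at level $u$, cover the set where $2^i\le 1+|x|/(wu)<2^{i+1}$ by $Cw$ intervals of radius $2^{i-1}u$, and sum the tails of the translated variables $X_\lambda$.

The *mesh* of $S_N$ is $(\xi N^{2/3})^{-1}+(\zeta N^{1/3})^{-1}\log N$. The mesh of $\mathcal L^z$ is $0$. A model satisfies $\mathbf H(R)$ if
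$$
d_1^{R^6}\le\varepsilon,\qquad d_r^{R^6}\le\varepsilon^{1/4},\qquad \mathfrak t_{R^4}\le R^{3/4},\qquad \text{mesh}\le\varepsilon^{40}.
$$
It is *close* if it satisfies the weaker bounds
$$
d_1\le K\varepsilon,\qquad d_r\le K\varepsilon^{1/4},\qquad \mathfrak t_\Lambda\le R,\qquad \text{mesh}\le\varepsilon^{30}.
$$

**Theorem 3.** Let $R_0$ be large, $R_{k+1}=R_k^{1+1/\mathsf b}$ and $N_{k+1}=K_kN_k$. Suppose that, in one normalization, $S_{N_k}$ satisfies $\mathbf H(R_k)$ for $k=0,\dots,20$. Then $S_N\to\mathcal L$ in a normalization obtained by a change (2.1) at scale $N_0$ with $|z|\le1/R_0$. The convergence as $N/N_0\to\infty$ is uniform over all models satisfying this hypothesis.

**Convention on errors.** In Sections 4–6 we suppress errors of size at most $\varepsilon^4$, both in passage values and in probabilities. One example is the error from composing layers by a maximum instead of a log-sum. This is legitimate for events $\{\text{value}\le0\}$. Every such value either contains a landscape layer, so that Lemma 6(i) applies, or is compared with one that does, at slightly shifted thresholds.

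## 3. Estimates for the directed landscape

We use the symmetries of $\mathcal L$ and two groups of known facts. Let $\mathcal R=\mathcal L+(y-x)^2/(t-s)$. Let $\mathcal L^{(2)}$ be the maximal total length of two paths that are disjoint except possibly at their endpoints.

**(L1)** ([DOV, Proposition 10.5, Corollary 10.7]; [DZ1, Lemma 6.7].) Outside a negligible event, the following hold on any region of polynomial size with $t-s\ge1/2$.

- $|\mathcal R|\le\Theta(t-s)^{1/3}$.
- Moving $x$ or $y$ by $d$ changes $\mathcal R$ by at most $\Theta\sqrt d+\varepsilon^{20}$. We omit the last term below.
- If $t-s\le r$, then $\mathcal L^{(2)}\ge-\sum_i(y_i-x_i)^2/(t-s)-R$.

Moreover, on $[-w,w]^4\cap\{t-s\ge1/2\}$, moving $s$ by $\tau\le(2w)^{-3}$ changes $\mathcal R$ by at most $\Xi\tau^{1/3}\log^{2/3}(1/\tau)$, where $\mathbb P(\Xi>u)\le Cw^{10}e^{-cu^{3/2}}$. The same results give $\mathfrak t_\lambda(\mathcal L)\le\Theta$ for polynomial $\lambda$.

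**(L2)** ([CH]; [DZ1, Theorem 1.3, Corollary 1.9], together with their mirror images. For measurability see [SV, Section 3] and [DZ1, Lemma 4.3].) Let $A=\mathcal L(\cdot,0;\cdot,t)$ and fix a *root* $x_0$. There is a parabolic Airy line ensemble $B$ with $B_1=A(x_0,\cdot)$ and the following properties.

- For an interval $J$, let $\mathcal F_J$ be generated by all of $B$ except $B_1$ inside $J$. Given $\mathcal F_J$, the curve $B_1$ on $J$ is a Brownian bridge of variance 2 conditioned to stay above $B_2$.
- One- and two-path values with all starting points $\ge x_0$ are last passage values across $B$, along paths that come from $-\infty$ and end on line 1. Changing $B_1$ on a bounded interval changes a path's length only through its increment along line 1. The mirror statement holds for starting points $\le x_0$.

In particular there are functions $T_x$, namely the passage values to line 2, which are $\mathcal F_J$-measurable for every bounded $J$ and satisfy
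$$
A(x,y)=B_1(y)+\sup_{z\le y}\big(T_x(z)-B_1(z)\big)\qquad(x>x_0).\tag{3.1}
$$
For $x<x_0$ the supremum is over $z\ge y$. With $T_{x_0}=B_2$, for every $x$ we have
$$
B_1(z)+T_x(z)\le A^{(2)}(\{x_0,x\};z,z).\tag{3.2}
$$

A *macroscopic problem* of polynomial length $n\ge R^{50}$ is a pair $f,g$ with finite supports in $[-2R^7n^{2/3},2R^7n^{2/3}]$. The weight of a path includes $f$ and $g$ at its endpoints. Let $M$ be the maximal weight. The *deficit* of a path is $M$ minus its weight.

At time $t$, let $h$ be the passage profile from $f$ and $\tilde g$ the passage profile to $g$. A point $y$ has deficit $M-h(y)-\tilde g(y)$. Put $t_*=\min(t,n-t)$. The geodesic from $f$ to a fixed point is almost surely unique, and its starting point is called the root of that point.

**Lemma 4.** For a macroscopic problem, outside a negligible event:

(i) A path of deficit at most $\delta$ moves at most $\Theta T^{2/3}+CR^7n^{-1/3}T$ in any time $T\ge\delta^3\ge1$.

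(ii) If $y$ has deficit at most $\delta\le t_*^{1/3}$ and $d=|y'-y|\le R^{-17}t_*^{2/3}$, then
$$
-2\Theta\sqrt d\le h(y')-h(y)\le\delta+2\Theta\sqrt d .
$$
The same holds for $\tilde g$.

*Proof.* By (L1), over a time $T\ge\delta^3$ the path deviates from its chord by at most $C\sqrt\Theta\,T^{2/3}$. Summing the changes of slope over dyadic scales gives (i).

Hence the optimal paths to and from $y$ have average slope at most $R^8t_*^{-1/3}$. Moving their endpoint to $y'$ gives the lower bounds in (ii). The upper bounds follow from $h+\tilde g\le M$. ∎

### Raising the top line

Let $\beta\ge0$ be piecewise linear, compactly supported and unimodal, with maximum $u$. To *boost at $x_0$* is to replace $B_1$ by $B_1+\beta$. By (L2) and the Cameron–Martin formula, the image of an event $E$ has probability
$$
\mathbb E\Big[1_E\exp\Big(-\tfrac12\int\beta'\,dB_1-\tfrac14\int\beta'^2\Big)\Big].\tag{3.3}
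$$

**Lemma 5.** The boosted sheet $\hat A$ satisfies $A(x,y)-u\le\hat A(x,y)\le A(x,y)+\beta(y)$, with equality on the right when $x=x_0$. For $x_1\le x_2$ and $y_1\le y_2$,
$$
\hat A^{(2)}(x_1,x_2;y_1,y_2)\le A(x_1,y_1)+A(x_2,y_2)+u .
$$

*Proof.* The first claim follows from (3.1). Suppose that $x_1,x_2$ lie on the same side of $x_0$. Two disjoint paths use disjoint intervals of line 1, so together they gain at most $u$.

Now let $x_1<x_0<x_2$. Work in a landscape whose line ensemble is the boosted one. Follow a geodesic from $x_0$ to $y_1$ until it first meets one of the two disjoint paths, and exchange the initial segments. This gives
$$
\hat A^{(2)}(x_1,x_2;\mathbf y)+\hat A(x_0,y_1)\le\max\big\{\hat A^{(2)}(x_0,x_2;\mathbf y)+\hat A(x_1,y_1),\ \hat A^{(2)}(x_1,x_0;\mathbf y)+\hat A(x_2,y_1)\big\}.
$$
Apply the bounds already proved. For the second entry use also $A(x_0,y_2)+A(x_2,y_1)\le A(x_0,y_1)+A(x_2,y_2)$. ∎

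**Lemma 6.** Let $t\ge1/2$ be polynomial, and let $f,g$ be arbitrary functions with supports in a polynomial range. Put $h(y)=\sup_x[f(x)+A(x,y)]$ and $M=\sup(h+g)$. Up to negligible probabilities:

(i) If the support of $g$ has diameter $w$, then $M$ lies in a given interval of length $\lambda$ with probability at most $C\lambda t^{-1/3}(\Theta+wt^{-2/3})$.

(ii) If $\lambda\ge1$ and $R\lambda^3\le t$, the points of deficit at most $\lambda$ meet at most $R$ cells of the grid $\lambda^2\mathbb Z$.

(iii) If $\varepsilon^2\le\rho\le1$, the probability that two points at distance at least $\rho$ both have deficit at most $\lambda$ is at most $C\Theta\lambda/\sqrt\rho$.

*Proof.* By approximation we may take the supports to be finite. Given $\beta$, boost at the leftmost starting point $x_0$ of a maximizer of $f+A+\beta+g$. By Lemma 5 the new value is $\max(h+\beta+g)$, and $x_0$ is the leftmost starting point of a new maximizer. So the images for different $x_0$ are disjoint. In each use below, (L1) makes the density in (3.3) at least $1/2$.

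(i) Let $\beta=u$ on the support of $g$, with ramps of length $t^{2/3}$. This shifts $M$ by $u$. Average over $0\le u\le ct^{1/3}/(\Theta+wt^{-2/3})$.

(ii) Let $\mathcal N_\lambda$ be the number of cells met. For one such cell, take $\beta=2\lambda$ on it, with ramps of length $(C\Theta\lambda)^2$. After the boost all maximizers lie in the support of $\beta$, and points that had deficit at most $\lambda$ have deficit at most $5\lambda$. Summing over cells gives
$$
\mathbb E\mathcal N_\lambda^q\le C_q\Theta^2\,\mathbb E\mathcal N_{5\lambda}^{q-1}+1 .
$$
So $\mathbb E\mathcal N_\lambda^q\le C_q\Theta^{2q}$ for every $q$, and Markov's inequality applies.

(iii) Let $U$ be the cell of length $\rho/4$ containing the leftmost maximizer of $h+g$, and let $x_0$ be its leftmost root. Let $G$ be the least deficit outside $U$ and its two neighbors. Boost at $x_0$ with $\beta=u$ on $U$ and ramps on the two neighbors, where $0\le u\le c\sqrt\rho/\Theta$.

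This preserves $(U,x_0)$. By (3.1), $G$ increases at rate at least 1 in $u$. So a given image comes from a configuration with $G\le\lambda$ for a set of $u$ of measure at most $\lambda$. Integrate (3.3) over $u$ and sum over $(U,x_0)$. ∎

### Contacts between near-optimal paths

Take two macroscopic problems of length $n$, possibly equal, with values $M_1,M_2$. Fix $t_0\ge0$. A *$\delta$-contact at time $t$* is a pair of paths, one for each problem, that have deficits at most $\delta$, are disjoint on $(t_0,t)$, and are within distance $\delta^2$ at time $t$.

**Lemma 7.** For $\delta\ge1$, summing over integers $t_0<t\le n-R^{30}\delta^3$,
$$
\sum_t\mathbb P(\delta\text{-contact at }t,\ |M_1|\le\delta)\lesssim\delta^4n^{-1/3}.
$$

*Proof.* Let $\mathcal Y(t)$ be the infimum of the total deficit over pairs of paths that are disjoint on $(t_0,t)$. It is nondecreasing in $t$. We turn a contact at $t$ into an increase of $\mathcal Y$ just after $t$.

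*Finding a regular scale.* Put $H=(\log R)^{1/10}$. Consider the scales $T=\delta^3\Theta^{20i}$, $i\ge1$, with $T':=\Theta^9T\le R\delta^3$. For $y\in\delta^2\mathbb Z$, call $T$ *regular* at $(y,t)$ if both of the following hold.

- For all $|z-y|\le3\Theta T'^{2/3}$,
$$
\mathcal L(y,t;z,t+T')\le\mathcal L(y,t;y,t+T)+\mathcal L(y,t+T;z,t+T')+HT^{1/3}.
$$
- For $x\in\{y,y\pm T^{2/3}\}$, we have $|\mathcal L(x,t;y,t+T)|\le HT^{1/3}$.

Move the starting time from $t$ to $t+T\Theta^{-9}$ and replace $H$ by $H/2$. By (L1), the modified conditions imply the original ones outside a negligible event. The modified conditions for different scales use disjoint time intervals. By (L1) again, each fails with probability at most $e^{-H}$. There are at least $c\log R/\log\log R$ scales. So outside a negligible event every $(y,t)$ in a polynomial range has a regular scale.

*Boosting.* Suppose that there is a contact at $t$ within $2\delta^2$ of $y$, and that $T$ is regular. Reroute both paths through $(y,t+T)$, and let them rejoin their old courses at time $t+T'$. By Lemma 4(i) and (L1), their deficits are now at most $2HT^{1/3}$.

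Boost the time-reversed sheet over $[t,t+T]$ at the root $(y,t+T)$. Use the tent centered at $y$ with half-width $T^{2/3}$ and height $u=60HT^{1/3}$. The existence of the rerouted paths, the values $M_a$ and regularity depend on this slab only through its sheet. So (3.3) applies, with density at least $e^{-CH^2}\ge1/R$.

Each $M_a$ increases by between $0.95u$ and $u$, and the rerouted paths now have deficit at most $u/20$. Thus $\mathcal Y(t)\le u/10$. By Lemma 5, a pair that is disjoint across the slab has total weight at most the old $M_1+M_2$ plus $u$. Thus $\mathcal Y(t+T)\ge0.9u$.

*Summing.* In the image we have $\mathcal Y(t)<u/2<\mathcal Y(t+T)$, which can hold for at most $T+1$ integers $t$. The point $y$ is near a point of deficit at most $u$, which leaves $\lesssim1$ choices by Lemma 6(ii). Finally $|M_1|\le2u$, which has probability $\lesssim\delta n^{-1/3}$ by Lemma 6(i). Sum over $t$, $y$ and the scales. ∎

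### A Gibbs property for general initial data

Fix a time $t$ and an interval $J=[y-\ell,y+\ell]$. For $x_0$ in the support of $f$, put $\bar B=f(x_0)+B_1$, and call $\max_x(f(x)+T_x)$ the *floor*. Let $\mathcal G_\ell(x_0)\in\mathcal F_J$ be the event that:

1. $f(x)+T_x-\bar B$ has negative supremum to the left of $J$ for $x>x_0$, and to the right of $J$ for $x<x_0$;
2. on $J$, the floor lies at least $R\sqrt\ell$ below the chord of $\bar B$;
3. the values of $\bar B$ at the endpoints of $J$ differ by at most $R\sqrt\ell$.

**Lemma 8.** (i) Condition on $\mathcal F_J$ and suppose that $\mathcal G_\ell(x_0)$ holds. Up to a negligible error in total variation, $h$ is a Brownian bridge on $J$, it is deterministic off $J$, and $x_0$ is the root of $y$.

(ii) Let $R^{10}\le\ell\le R^{-30}t_*^{2/3}$. Suppose that $y$ has deficit at most $R^4$ and that $\mathcal G_\ell$ fails for its root. Then, outside a negligible event, the problem has an $R^2\sqrt\ell$-contact with itself at time $t$, with $t_0=0$.

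*Proof.* (i) The bridge stays above the floor except with probability $e^{-cR^2}$. In that case (3.1) shows that $h=\bar B$ on $J$. It also shows that points $z\in J$ do not contribute to $h$ off $J$.

(ii) Condition 1 holds for the root of $y$. If $\bar B$ touches the floor in $J$, let $z$ be a touching point nearest to $y$. Then $h(z)=\bar B(z)$ by (3.1). Otherwise $h=\bar B$ on $J$. Then condition 3 holds by Lemma 4(ii), so condition 2 fails.

In either case there is $z\in J$ where $h=\bar B$ and the floor is within $2R\sqrt\ell$ of $h$. By (3.2), there are two disjoint paths from $f$ to $z$ with total weight at least $2h(z)-2R\sqrt\ell$. The point $z$ has deficit at most $R\sqrt\ell$ by Lemma 4(ii). ∎

## 4. Exchanging layers

Let $S$ be close. A *hybrid* is a sequence of at most $K^C$ independent layers, each taken from $S$ or from $\mathcal L$. By (2.2), outside an event of probability $\varepsilon^{20}$,
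$$
e_\alpha\le R^2+\varepsilon|x|\ \ \text{within each layer},\qquad S(x,s;y,t)\ge-\frac{(y-x)^2}{t-s}-R^2 .\tag{4.1}
$$
The first bound holds for all $x,y$ and $|\alpha|\le\Lambda$. The second holds for $|x|\le1/\varepsilon$, $|y-x|\le\Lambda$, and $s,t$ in two adjacent layers with $t-s\ge1$. The same bounds hold for $\mathcal L$. We work on this event.

**Locality.** For $|y-x|\le D$, (4.1) shows that lattice paths moving $\Lambda/3$ away from $x$ contribute at most $\varepsilon^{10}$ to a layer value. So the restrictions of a layer to such pairs, with $x$ in $\Lambda$-separated sets, can be coupled to independent copies up to suppressed errors. This coupling statement passes to limits in law. It therefore holds for landscapes, since Brownian LPP satisfies (4.1) uniformly (Section 8).

Paths in a hybrid are sequences of points at integer times. A *problem* has boundary data supported in $[-K^C,K^C]$. We also allow three modifications:

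- a potential of oscillation at most $4R^2$ at one time;
- confinement to a convex region;
- one *parabolic layer*, equal to $-(y-x)^2$ for $|y-x|\le D$ and to $-\infty$ otherwise.

A problem is *tame* if paths of deficit at most $10R^2$ have average slope at most $R^{3/2}$.

*All steps of such paths are at most $D$.* Indeed, a layer is bounded above by $R^2+\varepsilon|x|-\phi(y-x)$, where $\phi(d)=\sup_{|\alpha|\le\Lambda}(2\alpha d-\alpha^2)$ is convex and equals $d^2$ on $[-\Lambda,\Lambda]$. This first excludes paths reaching $|x|=1/\varepsilon$. Next compare any stretch of the path with a straight one. By Jensen's inequality, the average slope of either half differs from that of the stretch by at most $CR$. Bisect $O(\log K)$ times.

### One exchange

Take at most $r$ tame problems, possibly over different time intervals. Consider exchanging one layer. Condition on the other layers, and let $h_a,\tilde g_a$ be the profiles on its two sides. Let $\Psi_S$ and $\Psi_{\mathcal L}$ be the conditional probabilities that all values are at most 0.

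For the next two definitions, make this layer parabolic. Let $\mathcal B$ be the event that all values are then at most $R^2$. An interval $I$ is *active* for problem $a$ if some path entering the layer in $I$ then has weight at least $-2R^2$. Let $I^+$ be the $D$-neighborhood of $I$.

**Lemma 9.** Up to a suppressed error in $L^1$,
$$
\Psi_S-\Psi_{\mathcal L}=1_{\mathcal B}\sum_{\mathcal I}w_{\mathcal I}\sum_{I\in\mathcal I}D_I\Pi_I,\qquad \sum_{\mathcal I}|w_{\mathcal I}|\le R .\tag{4.2}
$$
Here each $\mathcal I$ is a deterministic family of $\Lambda$-separated intervals of length at most $R^4$. The factor $D_I$ is the difference between the probabilities, for the two kinds of layer, of
$$
\{h_a(x)+\text{layer}(x,y)+\tilde g_a(y)\le0\ \text{ for all }a,\ x\in I,\ y\in I^+\}.
$$
The factor $\Pi_I$ is a product of such probabilities over the other intervals of $\mathcal I$. Problems for which $I$ is inactive may be omitted from $D_I$.

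*Proof.* Off $\mathcal B$ some value is positive, by (4.1). On $\mathcal B$, paths of positive weight have deficit at most $3R^2$, so their steps are at most $D$.

Color consecutive cells of length $\Lambda$ periodically with $\lfloor R\rfloor$ colors. Let $V$ be the set of colors in which a path of positive weight enters the layer. For any set $Q$ of $q$ colors,
$$
\sum_{Q'\subset Q}(-1)^{|Q'|}1\{V\subset Q'\}=(-1)^q1\{V=Q\}.
$$
Average over $Q$. For a large constant $q$, the right side is then at most $\binom{\lfloor R\rfloor}{q}^{-1}\le\varepsilon^{10}$ in absolute value. This expresses $1\{V=\emptyset\}$ through the terms with $Q'\neq\emptyset$.

Deleting the colors in $Q'$ leaves a family $\mathcal I$. By locality, $\mathbb P(V\subset Q')$ factors over $\mathcal I$. Telescope the difference of the two products. The last assertion follows from (4.1). ∎

We have $|D_I|\le d_r(S)$. Summing over layers gives the **crude bound**: joint distribution functions of $r$ tame problems in two hybrids differ by at most $K^C\varepsilon^{1/4}$.

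Sometimes the event that all values are at most 0 is, at each layer, the event for a single problem. This happens if the problems share their initial data, or differ only in a potential at one time. Then any fixed number of problems is allowed, and the bound improves to $K^C\varepsilon$.

### Transfer and coalescence

Let $i_0$ be the least integer with $\rho_0:=\varepsilon^{0.85(2/3)^{i_0}}\ge\varepsilon^{1/(64r^2)}$. Put $r'=60(i_0+2)$ and $\kappa=\varepsilon^{1.1}$. Then $4r'+20\le r/2$.

Use a grid of mesh $\rho_0$ with an independent uniform offset. An *observation* is the cell containing the value of a tame problem, or the cell containing its geodesic at a given time.

**Lemma 10.** (i) Let $\varepsilon^{3/2}\le\rho\le1$ and $\lambda<1/4$. In any hybrid, the probability that a tame problem has two points at the same time, at distance at least $\rho$, both of deficit at most $\lambda$, is at most $K^C(\lambda/\sqrt\rho+\varepsilon/\lambda)$.

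(ii) The joint laws of at most $r/2$ observations in two hybrids are within $\varepsilon^c$ in total variation. This remains true on average after conditioning on the grid, on shared layers, and on independent randomness in the boundary data.

*Proof.* (i) For each dyadic $w\ge\rho/8$ up to $K^C$, color cells of length $w$ modulo 32. This gives $O(\log R)$ pairs of sets $U,U'$ at distance at least $\rho/8$, such that any two points at distance at least $\rho$ lie in the two sets of some pair.

Let $M_U$ be the value with a penalty 1 off $U$ at the given time. The event $\{M_U,M_{U'}\ge M-\lambda\}$ is covered by $K^C/\lambda$ cubes of side $\lambda$ near the diagonal of $\mathbb R^3$. By the crude bound, each cube has its landscape probability up to $K^C\varepsilon$. In the landscape apply Lemma 6(iii) to an adjacent layer.

(ii) Put $\lambda=\varepsilon^{1/(8r)}$. Sum the crude bound over $(K^C/\lambda)^r$ cubes. This couples the values of $r$ problems to within $\lambda$, except with probability $\varepsilon^{1/9}$. The crude bound is proved one layer at a time, so this also works conditionally.

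A geodesic lies in the cell $U$ when $M_U>M_{U^c}$. By (i) and the random offset, $|M_U-M_{U^c}|\le2\lambda$ has probability at most $K^C\sqrt\lambda$. The same bound holds for the probability that a value is within $\lambda$ of a grid point. Sum over the at most $(K^C/\rho_0)^{r/2}$ possible outcomes. ∎

**Lemma 11.** For at most $r$ macroscopic problems of length $n$, exchanging one layer changes their joint distribution function by $\lesssim n^{-1/3}d_r(S)$. For a single problem the change is $\lesssim n^{-1/3}d_1(S)$.

*Proof.* Add a bonus $4R^2$ on $I$. The values with and without the bonus determine whether $\mathcal B$ holds and $I$ is active. So Lemma 10 transfers the probability of this event to the landscape, after relaxing the thresholds by 1.

In the landscape, delete the parabolic layer. By (L1), applied to the longer side, this changes the relevant values by at most $R$. So the event implies that, for the landscape problem of length $n-1$,
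$$
|M|\le R^3,\qquad\text{and } I^+\text{ contains a point of deficit at most }R^3.\tag{4.3}
$$
By Lemma 6(i) and (ii), the expected number of such $I$ is $\lesssim n^{-1/3}$. Apply (4.2). ∎

A *run* of a family of paths is a stretch of at least $r'$ steps during which they all share a cell at each time.

**Lemma 12.** Let $\pi$ be the geodesic of a tame problem in a hybrid, without any of the three modifications. Outside an event of probability $\varepsilon^c$, the following hold for every family that contains $\pi$ and consists of paths optimal between their endpoints.

(i) The family has at most one maximal run.

(ii) Suppose that the family consists of the four geodesics from two initial functions to two points $y_-<y_+$, and that it has a run. Then the difference of the two final profiles is constant on $[y_-,y_+]$, up to $C\kappa$.

*Proof.* First fix $\rho\in[\varepsilon^{2},\rho_0]$. We claim that every path with steps at most $D$ has the following property. Among any 30 consecutive steps there is one for which the intervals of radius $\rho$ around its two endpoints have $\operatorname{def}\le\rho^{0.9}$.

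The function $\operatorname{def}$ is nonnegative and additive over rectangles. By (4.1), it is $\lesssim1$ on the product of a unit interval with its $3D$-neighborhood. Let $U,V$ range over intervals of length $3\rho$ with endpoints in $\rho\mathbb Z$. By translation invariance, for a given $U$ the expected number of $V$ within distance $2D$ with $\operatorname{def}(U,V)>\rho^{0.9}$ is $\lesssim\rho^{0.1}$. The layers are independent. So the expected number of chains of 30 such steps is at most $K^C\rho^{-1}(R^C\rho^{0.1})^{30}\le\rho$. This proves the claim outside an event of probability $\rho$.

Now let $\rho\ge\varepsilon^{0.85}$, and let an optimal path $\gamma$ be within $\rho$ of $\pi$ during two stretches of 30 steps. Exchange the two paths between a step of small $\operatorname{def}$ in the first stretch and one in the second. The total weight drops by at most $2\rho^{0.9}$. Since $\gamma$ is optimal, its middle part has deficit at most $2\rho^{0.9}$ in the problem of $\pi$. By Lemma 10(i), it is within $\rho^{3/2}$ of $\pi$.

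With $\rho=\rho_0$ this gives (i), because $\pi$ stays at distance more than $\rho_0^{3/2}$ from the random grid, except with probability $\varepsilon^c$.

For (ii), iterate $i_0+1$ times inside the run. The paths are then within $\varepsilon^{1.275}$ of $\pi$ for at least 30 steps. So in some layer they all cross a rectangle $U\times V$ with $\operatorname{def}\le\kappa$. By the quadrangle inequality, geodesics to intermediate points can be chosen to cross it too. On $U\times V$ the layer is within $\kappa$ of a function of $x$ plus a function of $y$. This gives (ii). ∎

## 5. Several problems, and loss of memory

In Sections 5 and 6, $m\in[K^{19},K^{20}]$ is an integer, and both $S$ and $S^{[1/m]}$ are close. Layers of $S$ are called *blocks*. Each block consists of $m$ layers of $S^{[1/m]}$, called *fine layers*.

Consider a macroscopic problem over at most $K$ blocks, and exchange fine layers in order of time. By (4.1) for blocks, near-optimal paths stay within $CR^2K$ of the origin, in block units. So in fine units we may restrict (4.2) to $|x|\le K^2m^{2/3}$. Any problem of length at least $m$ with data in this window is tame.

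**Proposition 13.** $\;d_r^{R^7}(S^{[K]})\lesssim K^{-1/3}d_r(S)+K^{-1}\varepsilon^{1/4}$.

*Proof.* Lemma 11 handles the first and last blocks. For the other blocks, exchange fine layers using (4.2).

Fix a fine time $t$ and an interval $I$, and write $I^+=[y_-,y_+]$. Call two active problems $a,a'$ *compatible* if the four geodesics from $f_a,f_{a'}$ to $y_\pm$ have a run, and so do the four geodesics from $y_\pm$ to $g_a,g_{a'}$.

Suppose that all active pairs are compatible. By Lemma 12(ii), the active problems reduce to a single one on $I\times I^+$, up to $C\kappa$. Hence $|D_I|\le K\varepsilon+R^C\kappa$. These terms total at most $K^C\varepsilon$.

Otherwise use $|D_I|\le K\varepsilon^{1/4}$. It suffices to prove
$$
\sum_{t,I}\mathbb P(\mathcal B,\ I\text{ active for }a\text{ and }a',\ \text{no run before }t)\lesssim m^{-1/3},\tag{5.1}
$$
since the other side is symmetric. By Lemma 12(i), the indicator that a run exists is the sum over $s$ of the indicators that a maximal run starts at $s$. Each of these involves at most $4(r'+2)$ observations. So Lemma 10 reduces (5.1) to the landscape. There, (4.3) and Lemma 4(ii) show that $y_\pm$ have deficit at most $2R^3$ for both problems.

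We show that the absence of a run gives an $R^4$-contact at $t$. Consider the pair of geodesics $f_a\to y_-$, $f_{a'}\to y_+$, and the pair $f_a\to y_+$, $f_{a'}\to y_-$. If either pair is disjoint, we are done.

Otherwise, switching paths at meeting points gives
$$
h_a(y_-)+h_{a'}(y_+)=h_a(y_+)+h_{a'}(y_-).
$$
By uniqueness, the common times of the first pair form an interval, and all four geodesics coincide on it. As there is no run, this interval has length less than $r'+2$. Enlarge it by 1 on each side within $[0,t]$, and replace the pair there by an optimal disjoint pair. By (L1) this costs at most $2R$. By the displayed identity, it does not matter which endpoint each new path reaches. So there is a contact.

Lemmas 7 and 6(ii) now give (5.1). ∎

Fix a macroscopic problem over $n\le K$ blocks. For a word $\mathsf w$ in $S$ and $\mathcal L$, let $P(\mathsf w)$ be the probability that the value in that hybrid is at most 0. Put
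$$
E_j=P(S^j\mathcal L^{n-j})-P(S^{j-1}\mathcal L^{n-j+1}),\qquad
E_j^{\rm lin}=P(\mathcal L^{j-2}SS\,\mathcal L^{n-j})-P(\mathcal L^{j-2}S\mathcal L\,\mathcal L^{n-j}).
$$

**Proposition 14.** For $3\le j\le n-1$, we have $|E_j-E_j^{\rm lin}|\le\varepsilon K^{-4}$.

*Proof.* Expand both differences over the fine layers of block $j$, using (4.2). At a fine time $t$, the two expansions have the same right profile $\tilde g$. Their left profiles $h,h'$ share all layers after the starting time $t_0$ of block $j-1$. Always $|D_I|\le K\varepsilon$.

Realize the probabilities in $\Pi_I$ with independent auxiliary layers. Then $1_{\mathcal B}\Pi_I$ is the conditional expectation of $1\{\sup(h+G_I)\le0\}$, where the function $G_I$ depends only on $\tilde g$ and the auxiliary layers. By Lemmas 10 and 6(i),
$$
\mathbb P(|\sup(h+G_I)|\le2\rho_0)\le\varepsilon^c,\tag{5.2}
$$
and the same holds for $h'$. Steps 1 and 2 are applied to each expansion separately.

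*Step 1: discard contacts.* Restrict to the intersection of two events.

- The geodesics from $f$ to the endpoints $y_\pm$ of $I^+$ share cells at times $t_0,\dots,t_0+r'$.
- For $\tilde g$, the event $\mathcal G_\ell$ holds at the root of $y_-$, with $\ell=R^{10}$.

We estimate the discarded terms in the landscape, by Lemma 10. If the first event fails there, uniqueness makes the two geodesics disjoint after time $t_0+r'$. Together with (4.3), this gives a contact. If the second fails, Lemma 8(ii) gives a contact in reversed time. By Lemmas 7 and 6(ii), the discarded terms total $\lesssim K\varepsilon m^{-1/3}$.

*Step 2: round the height.* Let $h^\circ=h-u$, where $u\in[0,\rho_0)$ is chosen so that $h^\circ(y_-)$ is a grid point. Let $\chi$ be a trapezoid equal to 1 on $I^+$ and supported in $[y_--\ell,y_-+\ell]$. Then
$$
D_I(h,\tilde g)=D_I(h^\circ,\tilde g+u\chi).
$$
By Lemma 8(i) and Cameron–Martin, shifting $\tilde g$ by $u\chi$ costs at most $C\rho_0$ in total variation. The shift changes $G_I$ by at most $\rho_0$. By (5.2), we may therefore replace $h$ by $h^\circ$ inside $D_I$, at a cost of $K\varepsilon^{1+c}$ per term.

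*Step 3: couple.* Condition on all shared randomness. By Lemma 10, we can couple the first $j-2$ blocks of the two hybrids so that the following agree, except with probability $\varepsilon^c$:

- the cells of the geodesics to $y_\pm$ at times $t_0,\dots,t_0+r'$;
- the cell of the profile at $y_-$;
- the cell of the value with terminal data $G_I$.

The restrictions of Step 1 then agree. By (5.2), so do the indicators involving $G_I$. By Lemma 12(ii), $|h^\circ-h'^\circ|\le C\kappa$ on $I$.

Each of the two probabilities defining $D_I$ is monotone in the left profile. So the two factors $D_I$ differ by at most the change in these probabilities between $h^\circ-C\kappa$ and $h^\circ+C\kappa$. By Lemma 6(i), applied to the next landscape layer, this change has expectation at most $K^C\kappa$.

Summing over all terms, the total error is at most $R^CK\varepsilon m^{-1/3}+K^C\varepsilon^{1+c}$. ∎

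## 6. The four moments

Let $h$ and $\tilde g$ be the landscape profiles on the two sides of the two middle blocks in $E_j^{\rm lin}$. They are the profiles of a landscape problem of length $n-2$ at time $t=j-2$. Assume that $t_*\ge n^{1/4}$ and that $n$ is at least a large absolute power of $R$. Put
$$
Z=-h-\tilde g,\qquad W=h-\tilde g .
$$
Scan the line from left to right. A *cluster* begins when $Z$ hits $2R^3$ and ends when $Z$ next hits $3R^3$. Its *shape* $\omega$ is the path of $(Z,W)$, with the starting position and the starting value of $W$ set to zero. Let $\tau(\omega)$ be its duration and $w(\omega)$ its increment of $W$.

A shape is *regular* if $\tau\le R^8$, if $Z>-R^3$ throughout, and if both profiles have modulus of continuity $R\sqrt d+\varepsilon^{15}$ on it. Regular shapes have $\tau\ge1$ and $|w|\le R^8$.

Let $\mathsf P$ be the law of the shape when $Z,W$ are independent Brownian motions of variance 4. Under $\mathsf P$, the probability of being regular is between $1/2$ and $3/4$.

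For a two-block kernel $Q$ and a regular shape, let $\psi_Q(\omega)$ be the probability that the value is at most 0 when the boundary data are the two profiles restricted to the cluster. For a lattice model, first shift $Q$ uniformly over one lattice period. This makes $\psi_Q$ independent of position and time. Put $\psi_Q=0$ on irregular shapes. Define
$$
\mathfrak m(S)=\int(\psi_{SS}-\psi_{S\mathcal L})(\omega)\,\big(1,\ w,\ w^2,\ \tau\big)\,\mathsf P(d\omega)\in\mathbb R^4 .
$$
A regular shape gives a tame problem. So by Lemma 9, the functions $\psi_{SS},\psi_{S\mathcal L},\psi_{\mathcal{LL}}$ differ by $\lesssim d_1(S)$. In particular $|\mathfrak m(S)|\lesssim d_1(S)$.

**Proposition 15.** Let $S,S'$ and their fine versions be close, with $d_1(S),d_1(S')\le\eta\le K\varepsilon$. For an absolute $C_0$ and $R^{C_0}\le n\le K$,
$$
d_1^{R^7}(S^{[n]},S'^{[n]})\le R^C\big(\eta\,n^{-1/12}+n\,|\mathfrak m(S)-\mathfrak m(S')|\big)+\varepsilon/K .
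$$

*Proof.* We must bound $\sum_j(E_j(S)-E_j(S'))$. By Lemma 11, the terms with $t_*<n^{1/4}$ total $\lesssim\eta n^{-1/12}$. In the other terms replace $E_j$ by $E_j^{\rm lin}$, using Proposition 14.

*Step 1: factorization.* We claim that, given the profiles, the probability that the value is at most 0 equals $\prod_i\psi_Q(\omega_i)$, where the product is over clusters.

If $\min Z\le-R^3$, both quantities vanish by (4.1). Otherwise all points of all clusters have deficit at most $4R^3$. By Lemmas 6(ii) and 4(ii), the clusters are then regular, and there are at most $R^8$ of them.

A maximizing path of positive weight has endpoints with $|x-y|\le2D$ and $h(x)+\tilde g(y)\ge-3R^2$. By (L1) on the longer side, $Z\le4R^2$ at $x$ or at $y$. By Lemma 4(ii), $Z<R^3$ within distance $3\Lambda$ of that point. So the path lies well inside one cluster, and locality gives the claim. The lattice shifts cause only suppressed errors.

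Put $\Delta=\psi_{SS}-\psi_{S\mathcal L}-\psi_{S'S'}+\psi_{S'\mathcal L}$ and $\psi=\psi_{\mathcal{LL}}$. Expanding the products gives
$$
E_j^{\rm lin}(S)-E_j^{\rm lin}(S')=\mathbb E\sum_i\Delta(\omega_i)\prod_{i'\ne i}\psi(\omega_{i'})+O(R^C\eta^2).\tag{6.1}
$$

*Step 2: choice of a Brownian interval.* Consider the clusters that start in $[y,y+1)$, where $y\in\mathbb Z$. Partition according to the two roots of $y$. Let $\ell$ be the largest dyadic number in $[R^{40},\ell_{\max}]$ for which $\mathcal G_\ell$ holds for both profiles, where
$$
\ell_{\max}=\min(n^{1/2},\,R^{-30}t_*^{2/3}).
$$
For fixed roots, the event that this largest number equals $\ell$ is measurable with respect to the two fields $\mathcal F_J$, $J=[y-\ell,y+\ell]$. Condition on these fields.

By Lemma 8(i), $(Z,W)$ is then a planar Brownian bridge on $J$ and is fixed off $J$. The heat kernel $\mathsf p$ between its endpoints is at least $e^{-R^3}$. We may assume that $|Z|\le R^2\sqrt\ell$ at the endpoints, since otherwise the bridge has negligible probability of reaching the level $2R^3$.

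Start free Brownian motion at position $x$ from $(3R^3,w)$. Let $v(x,w)$ be its density at the prescribed right endpoint, weighted by the product of $\psi$ over all later clusters. By the strong Markov property, a cluster starting at position $x$ with $W=w$ contributes to (6.1) the weight of the earlier clusters times
$$
\mathsf p^{-1}\int\Delta(\omega)\,v\big(x+\tau(\omega),\,w+w(\omega)\big)\,\mathsf P(d\omega).\tag{6.2}
$$

*Step 3: smoothness of $v$.* We claim that for $|x-y|\le2R^8$ and $i+i'\le3$,
$$
|\partial_x^i\partial_w^{i'}v|\le R^C\ell^{-i-i'/2}\,v+e^{-cR^4}.\tag{6.3}
$$
Between clusters there are *gaps*, in which $Z$ moves from $3R^3$ to $2R^3$. The duration and $W$-increment of a gap have density
$$
\Gamma(s,u)=cR^3s^{-2}\exp\big(-(R^6+u^2)/(8s)\big).
$$
The function $v$ is a sum of convolutions of nonnegative kernels on $\mathbb R_+\times\mathbb R$, alternating between gaps and weighted clusters. The last factor is either an unfinished gap, which is a killed heat kernel, or an unfinished cluster.

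A complete cluster kernel has mass at most $3/4$, and $\Gamma$ is bounded. So the terms with more than $R^4$ clusters total at most $e^{-cR^4}$. The same holds for their derivatives, since the derivatives of $\Gamma$ are bounded too.

In every other term, some gap has duration at least $\ell/R^5$. Let $\chi$ be a smooth cutoff rising from 0 to 1 between $\ell/(2R^5)$ and $\ell/R^5$. With $s_k$ the gap durations, insert
$$
1=\sum_k\chi(s_k)\prod_{k'<k}(1-\chi(s_{k'})).
$$
In the $k$th term let all derivatives fall on the factor $\chi\Gamma$. The formula for $\Gamma$ gives
$$
|\partial_s^i\partial_u^{i'}(\chi\Gamma)|\lesssim\ell^{-i-i'/2}\,\Gamma\qquad\text{for }|u|\le R^2\sqrt\ell,\ s\le2\ell .
$$
For larger $|u|$ the left side is at most $e^{-cR^4}$. The killed heat kernel satisfies the same bounds. There are at most $R^4+1$ choices of $k$, so (6.3) follows.

Since $\ell\ge R^{40}$, the first-order bounds show that $v$ changes by at most a constant factor over regular shapes, up to the additive error. Expand $v$ in (6.2) to second order in $w(\omega)$ and to first order in $\tau(\omega)$. The polynomial part involves exactly the four entries of $\mathfrak m(S)-\mathfrak m(S')$. The remainder is $\lesssim\eta\ell^{-3/2}v$. So, up to a negligible error, (6.2) is in absolute value at most
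$$
R^C\big(|\mathfrak m(S)-\mathfrak m(S')|+\eta\ell^{-3/2}\big)\tag{6.4}
$$
times the same expression with $\Delta$ replaced by the indicator of regularity.

*Step 4: summation.* It follows that the contribution of $(y,\ell)$ is at most (6.4) times the probability that $\ell$ is selected, $y$ has deficit at most $R^4$, and $|M|\le2R^3$. If no $\ell$ is selected, the same bound holds trivially with $\ell=R^{40}$. By Lemma 6(ii), there are $\lesssim1$ such points $y$ at each time.

The terms involving $\mathfrak m$ therefore total $\lesssim n|\mathfrak m(S)-\mathfrak m(S')|$. It remains to sum the terms $\eta\ell^{-3/2}$.

If $\ell$ is not the largest allowed scale, Lemma 8(ii) gives a $CR^2\sqrt\ell$-contact at $t$ in one of the two time directions. By Lemma 7 these terms total
$$
\lesssim\eta\sum_{\ell\le n^{1/2}}\ell^{-3/2}\,\ell^2\,n^{-1/3}\lesssim\eta\,n^{-1/12}.
$$
By Lemma 6(i), the terms at the largest scale total
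$$
\lesssim\eta\,n^{-1/3}\sum_t\big(n^{-3/4}+t_*^{-1}\big)\lesssim\eta\,n^{-1/12}.\qquad∎
$$

## 7. Proof of Theorem 3

In the next two propositions, $S=S_N$ satisfies $\mathbf H(R)$ and $S^{[1/m]}$ is close.

**Proposition 16.** There is $z$ with $|z|\lesssim\varepsilon$ such that
$$
d_1^{R^7}\big(S^{[K]},(\mathcal L^z)^{[K]}\big)\lesssim\varepsilon K^{-1/12}.
$$
Moreover, for every $\lambda\le1$, the model $(\mathcal L^z)^{[\lambda]}$ has $d_1^{R^6}\lesssim\varepsilon$ and $d_r^{R^6}\le\varepsilon^{1/3}$.

*Proof.* We use three observations.

- Rescaling by $n$ sends $z$ to $(z_1,z_2,n^{2/3}z_3,n^{1/3}z_4)$.
- Changing $z_1,z_3,z_4$ by at most $u$ changes $d_1^{R^7}$ by $\lesssim u$, up to a negligible error. This follows from (L1) and Lemma 6(i).
- For small parameters, $d_1(\mathcal L^z,\mathcal L^{z'})\ge c|z-z'|$. Indeed, the one-point law at displacement $d\in\{0,\pm1\}$ is Tracy–Widom with scale $e^{z_1+z_2/3}$ and location $-e^{z_1-z_2}d^2+z_3+z_4d$.

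Let $\eta=R^{C_3}\varepsilon$ and $\eta'=R^{-C_1}\eta$, with absolute constants $C_1\le C_3$ chosen below. Put
$$
\Phi(\tau)=\sup_{|s|\le1}d_1^{R^6}\big(\mathcal L^{(0,s,0,0)},\mathcal L^{(0,s+\tau,0,0)}\big).
$$
This function is continuous, by continuity of $\mathcal L$ and the uniform anticoncentration in Lemma 6(i). Let $\tau_0$ be the first $\tau$ with $\Phi(\tau)=\eta$. Then $\tau_0\le C\eta$. Define
$$
\mathcal Q=\{|z_2|\le\tau_0,\ \ |z_1|,|z_3|,|z_4|\le\eta'\}.
$$
If $C_1$ is large, then $d_1^{R^6}((\mathcal L^z)^{[\lambda]})\le2\eta$ for $z\in\mathcal Q$ and $\lambda\le1$. By KPZ scaling and the spatial modulus of continuity, the corresponding $d_r^{R^6}$ is $\lesssim\varepsilon^{1/2}$. So these models are close.

Suppose that $z,z'\in\mathcal Q$ and $z-z'\in\partial\mathcal Q$. We claim that for $1\le n\le K$,
$$
d_1^{R^7}\big((\mathcal L^z)^{[n]},(\mathcal L^{z'})^{[n]}\big)\ge c\eta' .
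$$
If one of the rescaled coordinates $1,3,4$ differs by at least $\eta'$, use the one-point laws. Otherwise $|z_2-z_2'|=\tau_0$. Making the other coordinates equal costs at most $\eta/2$. They can then be absorbed into the test functions, and by scaling the remaining distance is at least $\Phi(\tau_0)=\eta$. This proves the claim.

Apply Proposition 15 to this pair, with $n$ a sufficiently large absolute power of $R$. We get
$$
|\mathfrak m(\mathcal L^z)-\mathfrak m(\mathcal L^{z'})|\ge R^{-C_2}\eta,\tag{7.1}
$$
where $C_2$ does not depend on $C_3$. Choose $C_3$ so that the right side exceeds $|\mathfrak m(S)|$.

The map $\mathsf M(z)=\mathfrak m(\mathcal L^z)$ is continuous, and $\mathsf M(0)=0$. By (7.1), neither of the homotopies
$$
\mathsf M(z)-s\,\mathfrak m(S),\qquad \mathsf M\Big(\frac z{1+s}\Big)-\mathsf M\Big(\frac{-sz}{1+s}\Big)\qquad(0\le s\le1)
$$
vanishes on $\partial\mathcal Q$. The second ends at an odd map, which has nonzero degree by Borsuk's theorem. Hence $\mathsf M(z)=\mathfrak m(S)$ for some $z\in\mathcal Q$. Apply Proposition 15 to $S$ and $\mathcal L^z$, with $n=K$. ∎

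**Proposition 17.** $\;\mathfrak t_{R^5}(S^{[K]})\le R^{1/2}$.

*Proof.* Work in block units. The relevant tilts and slopes are then at most 1. Let $\chi_j\ge1$ be the least common bound for $e_\alpha-|x|/K^2$ in block $j$, over $|\alpha|\le2$, and for the translates of $Y_\Lambda$ at time $j$ with $|x|\le K^2$. By (2.2), $\mathbb E\chi_j^p\le K^3R^p$. These variables are 1-dependent. Put
$$
\chi^*=\max_j\chi_j,\qquad \Sigma=\sum_j\chi_j1\{\chi_j>\sqrt K\}.
$$
By Rosenthal's inequality, both have $L^p$ norm at most $K^{5/p}R$. Fix a constant $q\gg p$.

*Upper bound.* Using the tilts $\alpha\pm\frac12$, a step of size $d$ from $x$ has $e_\alpha\le\chi_j+|x|/K^2-|d|+2$. The penalty in the rescaled variable $X$ is $K^{-1/3}|x_0|$ in block units. So paths that leave $[-K^2,K^2]$ contribute at most $\Sigma$.

Let $E(s,t)$ be the largest excess $e_\alpha$ of a confined path between integer times $s<t$. This is the value of a tame problem. By the crude bound and (L1),
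$$
\mathbb P\Big(\max_{s<t}E(s,t)>2\Theta K^{1/3}\Big)\le\sqrt\varepsilon .
$$
The array $E$ is subadditive and has independent increments. As in the Hoffmann-Jørgensen inequality, restart it each time this level is exceeded. This gives $\max E\le q(2\Theta K^{1/3}+2\chi^*)$, except with probability $\varepsilon^{q/2}$. Take a union over a $K^{-3}$-net of tilts. The partial blocks at the two ends add at most $C\chi^*$.

*Lower bound.* We use independent corridors, as in [GH]. Round the two endpoints to integer points. Let $\rho$ denote the time distance to the nearer end. At the dyadic values $\rho\ge R^5$, mark the points at distance $i\Theta^3\rho^{2/3}$ from the chord, for $i=1,\dots,q$. For each $i$, join consecutive marked points inside parallelograms of half-width $\Theta^2\rho^{2/3}$.

By (L1) and the crude bound, each of these $q$ corridors falls short of the parabolic value by at most $\Theta^7K^{1/3}$, except with probability $\sqrt\varepsilon$. The corridors are $2\Lambda$-separated. Using the restricted lattice paths from the locality argument makes them exactly independent. So all of them fail with probability at most $\varepsilon^{q/2}$. Joining a corridor to the true endpoints costs at most $R^6\chi^*$. Take a union over the $K^C$ rounded endpoints.

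*Conclusion.* The exceptional events have total probability at most $\varepsilon^p$. On them, bounding one block at a time gives $K^2+\Sigma$. Therefore
$$
K^{1/3}\,\mathfrak t_{R^5}(S^{[K]})\le\Theta^8K^{1/3}+R^8K^{5/p}+K^2\varepsilon .\qquad∎
$$

**Induction.** Note that $\varepsilon_{k+1}=\varepsilon_k/R_k$. Let $k\ge20$. Suppose that each $S_{N_i}$, $i\le k$, satisfies $\mathbf H(R_i)$ in its own normalization, and that successive normalizations are equal or differ as in Proposition 16.

Put $R=R_k$ and $m=N_k/N_{k-20}$. Since $\mathsf b$ is large, $R_{k-20}\ge R^{0.99}$ and $m\in[K^{19},K^{20}]$. Also $\varepsilon_{k-20}\le R^{20}\varepsilon$. By the last assertion of Proposition 16 and the triangle inequality, $S_{N_{k-20}}$ is close in the current normalization. The slack between $\mathbf H$ and closeness absorbs the small changes of windows, tilts and tail constants.

Apply Propositions 13, 16 and 17 to $S=S_{N_k}$, and change the normalization by (2.1). At scale $N_{k+1}$ this change has size $\lesssim K\varepsilon$, so it alters $d_r$ by at most $\varepsilon^{1/3}$. Since $\mathsf a$ is large, both distances improve by the required factor, and so does the mesh. Thus $\mathbf H(R_{k+1})$ holds.

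The changes are summable, so the normalizations converge. In the units of stage $k$, the limit differs from the $k$th normalization by $\lesssim\varepsilon_k$.

**Convergence.** Let $N_{k+1}\le N\le N_{k+2}$, and use blocks of length $N_k$. At scale $N$, the $k$th normalization differs from the limiting one by $o(1)$.

Take two pairs of integer points in block units. By the crude bound, the difference of their passage values obeys the landscape tail bound, up to a shift of 2 and an error $K^C\varepsilon^{1/4}$. There are only $K^C$ such pairs. So dyadic chaining with the two-point bounds of [DOV, Section 10] gives equicontinuity on this mesh. By (4.1) and the triangle inequality, every other value lies between two nearby mesh values, up to $CR^2=o(K^{1/3})$. Hence $S_N$ is tight, with continuous limit points.

Every limit point has independent increments and satisfies the reverse triangle inequality. By the crude bound, its joint laws from one starting point to finitely many endpoints are those of $\mathcal L$. These three properties characterize $\mathcal L$ [DZ2, Theorem 1.1]. All errors depend only on $R_k$, which gives the uniformity. ∎

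## 8. Proof of Theorem 1

It remains to verify the hypothesis of Theorem 3. Fix $R_0$.

**Brownian LPP.** Let $\mathsf B[(s,i)\to(t,j)]$ be the Brownian last passage value from time $s$ on line $i$ to time $t$ on line $j$. For real $n$ put
$$
S^n(x,s;y,t)=n^{1/6}\Big(\mathsf B\big[(s,\lfloor ns+2n^{2/3}x\rfloor)\to(t,\lfloor nt+2n^{2/3}y\rfloor)\big]-2\sqrt n(t-s)-2n^{1/6}(y-x)\Big).
$$
This is the field of [DOV, Theorem 1.5] after the change of coordinates $(x,s)\mapsto(-x,s+2xn^{-1/3})$. So $S^n\to\mathcal L$ uniformly on compact sets, with all moments. Together with Lemma 6(i), this makes both distances tend to 0 on any fixed window. It also controls $Y_\lambda$.

To bound $X_\lambda$, first restrict to $|x|\le1$. Put $i=\lfloor x-\alpha(1+s)\rfloor$ and $j=\lfloor y+\alpha(2-t)\rfloor$. By the triangle inequality,
$$
e_\alpha(x,s;y,t)\le e_\alpha(i,-1;j,2)-e_\alpha(i,-1;x,s)-e_\alpha(y,t;j,2).
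$$
For each $i$ and $j$, the suprema of the last two terms range over compact sets of size $O(\lambda)$. For large $n$ they have $L^q$ norm at most $C_q\log^2\lambda$.

A passage value across $k$ lines in time 3 is distributed as a largest GUE eigenvalue [Ba]. It is at most $2\sqrt{3k}+k^{-1/6}\varrho$, where $\varrho_+$ has all moments bounded uniformly in $k$ [LR]. The deterministic part, once rescaled, is concave in $j-i$ and converges to $-(j-i)^2/3$. So it contributes at most $1-(|j-i|-10\lambda)_+$ to the first term. The rescaled fluctuation is at most $\varrho_+$ if $k\ge n$. If $k<n$ it is at most $n^{1/6}\varrho_+$, while $|j-i|\ge n^{2/3}/2$.

Summing $q$th moments over $i,j$ gives the bound $C_q\lambda^{3/q}\log^3\lambda$ for the $L^q$ norm. Summing over the unit cells of $x$, with the penalty $|x|$, costs one moment. Hence, for all large $n$ and all $k\le20$, the field $S^n$ satisfies the first three inequalities of $\mathbf H(R_k)$ with room to spare.

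**The lattice model.** Fix such a large $n_0$, also with $n_0^{-2/3}\le\varepsilon_{20}^{40}$. Put $N_0=\lceil n_0/\theta\rceil$ and
$$
\mu=\mathbb E\omega^0+2\sigma\sqrt\theta,\qquad \nu=\sigma\theta^{-1/2},\qquad \xi=2\theta^{2/3},\qquad \zeta=\sigma\theta^{-1/6}.
$$
Then $S_N$ is given by the formula for $S^n$, with $n=\theta N$ and with $\mathsf B$ replaced by
$$
\frac{F-N(t-s)\,\mathbb E\omega^0}{\sigma\sqrt N}.
$$
Let $\theta\to0$ with $N=N_k$, $k\le20$, so that $n$ stays bounded. Take $p_0=p+10$.

On any fixed number of lines, Donsker's theorem gives uniform convergence to $\mathsf B$, with moments of order $p+5$. The weights $\omega^1$ and the entropy of the paths contribute $o(\sqrt N)$. This controls $Y_\lambda$ and the two distances. The mesh condition also holds for small $\theta$.

Only $X_\lambda$ involves unboundedly many lines. Its linear terms charge at least $n^{-1/2}/2$ per line crossed, up to a bounded additive constant. Divide the lines into groups of $k_0$. For small $\theta$, the largest centered passage value within a group has mean at most $2\sqrt{k_0}+C$, including the crossing weight and the entropy. These variables are independent and have bounded moments of order $p+5$.

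For large $k_0$, the contribution of distant endpoints is therefore dominated by a random walk with negative drift. Together with the penalty $|x|$, this shows that lines outside a large fixed range contribute arbitrarily little in $L^p$, uniformly in small $\theta$. So the bound on $X_\lambda$ transfers as well.

Thus the hypothesis of Theorem 3 holds for all $\theta\le\theta_0$. Since $N/N_0\to\infty$ exactly when $\theta N\to\infty$, the stated convergence follows.

Finally, the Tracy–Widom limit determines $\mu(\theta)$ and $\zeta(\theta)$ uniquely. As $\theta\to0$ we may take $R_0$ arbitrarily large, so the bound $|z|\le1/R_0$ gives their asymptotics. ∎
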